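# Eigenfunction and resolvent bounds on flat tori beyond decoupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain conjectured that Laplace eigenfunctions of frequency $\lambda$ on $\mathbb T^n$ are bounded in $L^{2n/(n-2)}$ up to a factor $\lambda^\varepsilon$. Decoupling gives this only up to the exponent $2(n+1)/(n-1)$. We pass that exponent in dimension three, where we reach $L^5$, and in all large dimensions, where we prove the conjecture on all but a fraction $O(1/n)$ of the range of exponents that was open. We also prove uniform resolvent estimates on every flat torus with any exponent below $(n-1)/(n+1)$.

## 1. Introduction

Throughout, $n\ge3$, $e(t)=e^{2\pi it}$, and
$$\sigma=\frac12-\frac1p,\qquad p^*=\frac{2n}{n-2}.$$
Thus $p=p^*$ corresponds to $\sigma=1/n$. We write $A\lessapprox B$ if $A\le C_\varepsilon\lambda^\varepsilon B$ for every $\varepsilon>0$. Implicit constants may depend on the torus and on fixed exponents. On a flat torus, $P_{\lambda,\delta}$ denotes the projection onto the characters $e(\xi\cdot x)$ with $\big||\xi|-\lambda\big|\le\delta$.

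Dos Santos Ferreira, Kenig and Salo [DKS] asked how close to the spectrum uniform Sobolev estimates can hold. For $0<\rho\le1$, consider the estimate
$$\big\|(\Delta+(\lambda+i\mu)^2)^{-1}\big\|_{(p^*)'\to p^*}\lesssim1\qquad(\lambda\ge1,\ |\mu|\ge\lambda^{-\rho}).\tag{1}$$
Bourgain, Shao, Sogge and Yao [BSSY] proved that (1) is equivalent to
$$\|P_{\lambda,\delta}\|_{2\to p^*}\lesssim(\lambda\delta)^{1/2},\qquad\delta=\lambda^{-\rho}.\tag{2}$$

On $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, the optimal case $\rho=1$ is, up to $\lambda^\varepsilon$, the critical case of Bourgain's conjecture [B1]. Let $N=\lambda^2$ be a positive integer. Call $f$ an *eigenfunction* if $\hat f$ is supported in $S_N=\{k\in\mathbb Z^n:|k|^2=N\}$. The conjecture is
$$\|f\|_p\lessapprox(1+\lambda^{n\sigma-1})\|f\|_2,\qquad2\le p\le\infty.\tag{3}$$

### Previous results

Bourgain and Demeter [BD] proved (3) for $\sigma\le\frac1{n+1}$ and, when $n\ge4$, for $\sigma\ge\frac1{n-1}$. This leaves open a window of radius about $n^{-2}$ around $\sigma=1/n$. At $p^*$, interpolation loses $\lambda^{1/(2n)}$. Pezzi [P] removed the $\lambda^\varepsilon$ for $p>2n/(n-4)$.

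For $n=3$, (3) was known only for $p\le4$ and $p=\infty$. Mudgal's work [M] gives $\|f\|_6\lessapprox\lambda^{1/9}\|f\|_2$; see [GMP, §1.2].

In [BSSY], (1) was proved on $\mathbb T^n$ with $\rho=O(1/n)$. The authors contrasted this with Hlawka's exponent $\frac{n-1}{n+1}$, which is available at $p=\infty$, and asked for improvements. Hickman [H] reached $\rho=\frac13+O(\frac1n)$. Germain and Rydin Myerson [GM] obtained (2), up to $\lambda^\varepsilon$, for $\rho=\frac{3n-4}{5n-4}<\frac35$. They conjectured that for $\lambda^{-1}\le\delta\le1$,
$$\|P_{\lambda,\delta}\|_{2\to p}\lessapprox(\lambda\delta)^{(n-1)\sigma/2}+\lambda^{n\sigma-1/2}\delta^{1/2}.\tag{4}$$
For $n=3$, Germain, Rydin Myerson and Pezzi [GMP] proved (4) for $\delta\ge\lambda^{-1/2}$ and (2) for $\rho<1/2$.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every $n\ge C$, conjecture (3) holds whenever
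$$|\sigma-1/n|\ge Cn^{-3}.$$
At the critical exponent, $\|f\|_{p^*}\lesssim\lambda^{C/n^2}\|f\|_2$.

**Theorem 2.** Every eigenfunction on $\mathbb T^3$ satisfies $\|f\|_5\lessapprox\|f\|_2$.

Interpolating with $\|f\|_\infty\lessapprox\lambda^{1/2}\|f\|_2$ gives $\|f\|_6\lessapprox\lambda^{1/12}\|f\|_2$.

**Theorem 3.** On every flat torus of dimension $n\ge3$:

(a) conjecture (4) holds for all $2\le p\le\infty$ and $\lambda^{-\frac{n-1}{n+1}}\le\delta\le1$;

(b) the uniform resolvent estimate (1) holds for every $\rho<\frac{n-1}{n+1}$.

Theorem 3 is new for $n\ge4$. Its exponent tends to the optimal value $1$ as $n\to\infty$.

Theorems 1 and 2 also give bounds in the whole region $|\operatorname{Im}\zeta|\ge1$ proposed in [DKS]:
$$\|(\Delta_{\mathbb T^n}+\zeta)^{-1}\|_{(p^*)'\to p^*}\lesssim_\varepsilon\begin{cases}|\zeta|^{C/n^2+\varepsilon},&n\ge C,\\ |\zeta|^{1/12+\varepsilon},&n=3.\end{cases}$$
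Indeed, by [BSSY, §2] the part of the resolvent outside a unit spectral window is uniformly bounded. Inside the window, each eigenprojection has norm equal to the square of the best eigenfunction bound, and $\sum_N|4\pi^2N-\zeta|^{-1}$ is logarithmic.

We do not prove the full conjecture (3). The constant $C$ is effective but large, and we obtain no new eigenfunction bound for $4\le n<C$.

### Methods and credit

For Theorem 1 we replace the equation $|k|^2=N$ by a congruence modulo a product of two well-chosen primes. We then split a level set into approximate groups, and show that any two of them interact at very few times of the Schrödinger flow. Averaging over prime moduli goes back to Bourgain. The repulsion between times is modelled on the gap principle of Bentkus and Götze [BG].

Theorem 2 uses an arithmetic form of the high–low method [GMW]. Theorem 3 combines decoupling with a height function of the kind introduced by Eskin, Margulis and Mozes [EMM]. The three proofs are independent. In each, $\lambda$ may be assumed large.

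## 2. A repulsion lemma

Let $q=r\ell$, where $r,\ell$ are distinct odd primes. Put $G=(\mathbb Z/q)^n$ and $Q=q^{n/2}$. For $s\in(\mathbb Z/q)^\times$ define the unitary matrix
$$T_s(x,y)=Q^{-1}e(s|x-y|^2/q),\qquad x,y\in G.$$

**Lemma 4.** There is an absolute constant $C_0\ge2$ with the following property. Suppose that $X\subset G$ has $|X|\le Q$ and has at most $m$ points in each residue class modulo $r$. Let $M\ge2$ satisfy $\ell^n\ge m^2M^{C_0}$. Then, for any $\Sigma\subset(\mathbb Z/q)^\times$ with $|\Sigma|\le M$ and any $|c_s|\le1$,
$$\Big\|\sum_{s\in\Sigma}c_s1_XT_s1_X\Big\|_{2\to2}\le\frac{\ell|X|}Q+3.$$

*Proof.* Norms on $G$ use counting measure. Let $\beta_s(A,B)$ be the norm of the $A\times B$ submatrix of $T_s$. It equals the norm of the same submatrix of the symmetric unitary matrix $\mathcal F_s(x,y)=Q^{-1}e(-2s\,x\cdot y/q)$.

**Step 1: decomposition.** Suppose $X'\subset X$ and $\beta=\beta_s(X,X')>1/M$ for some $s$. Take top singular vectors $v$ on $X'$ and $w$ on $X$, of norm one. Since $v=\beta^{-1}1_{X'}\mathcal F_s^*w$, we have $\|v\|_\infty\le MQ^{-1/2}$.

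Let $E(X')$ count the solutions of $y_1+y_2=y_3+y_4$ in $X'$. By Cauchy–Schwarz and orthogonality,
$$M^{-4}Q^{-1}\le\|\mathcal F_sv\|_4^4\le Q^{-2}\|v\|_\infty^4E(X').$$
Hence $E(X')\ge M^{-8}Q^3$, and in particular $|X'|\ge M^{-3}Q$.

By the Balog–Szemerédi–Gowers theorem and Plünnecke's inequality [TV], a set $Y$ with $E(Y)\ge|Y|^3/H$, where $H\ge2$, has a subset $A$ with $|A|\ge H^{-O(1)}|Y|$ and $|2A-2A|\le H^{O(1)}|Y|$. So there is $A\subset X'$ with
$$|A|\ge Q/K,\qquad|2A-2A|\le KQ,\tag{5}$$
where $K$ is an absolute power of $M$.

Removing such sets repeatedly, we get $X=X_0\sqcup A_1\sqcup\dots\sqcup A_k$. Here $k\le K$, each $A_i$ satisfies (5), and $\beta_s(X,X_0)\le1/M$ for every $s$.

**Step 2: repulsion.** Put $\kappa=1/(MK)$, and fix $A=A_i$ and $B=A_j$. We claim that each class modulo $\ell$ contains at most one $s$ with $\beta_s(A,B)>\kappa$.

Suppose $s\ne s'$ are two such values. Set $g_s(h)=\big|\sum_{y\in B}e(2s\,h\cdot y/q)\big|^2$. Summing fourth powers of singular values gives
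$$\kappa^4<Q^{-4}\sum_{x,x'\in A}g_s(x-x')\le Q^{-3}\sum_{h\in A-A}g_s(h),$$
and the same holds for $s'$. Let $E$ count the solutions of $s(y_1-y_2)=s'(y_3-y_4)$ in $B$. By orthogonality, $\sum_{h\in G}g_s(h)g_{s'}(h+z)\le Q^2E$ for every $z$. Therefore
$$\kappa^8Q^6<\sum_{z\in2A-2A}\ \sum_{h\in G}g_s(h)g_{s'}(h+z)\le KQ^3E.$$

Fixing the most popular pair $(y_2,y_4)$, we find $B'\subset B$ and $c\in G$ with
$$|B'|\ge\kappa^8Q/K,\qquad sB'\subset s'B+c.$$
Thus $(s-s')B'\subset s'(B-B)+c$. Multiplication by $s-s'$ has kernel $rG$ and image $\ell G$. So $B-B$ has at least $|B'|/m$ elements in a single coset of $\ell G$.

Suppose $B$ meets exactly $b$ cosets of $\ell G$. Then $b|B'|/m\le|B+B-B|\le KQ$, so
$$b\le mK^2\kappa^{-8}.$$

On the other hand, let $v$ be supported on $A$. Plancherel modulo $r$, followed by Cauchy–Schwarz in each class modulo $r$, gives
$$\sum_{y\in y_0+\ell G}|\mathcal F_sv(y)|^2\le m\ell^{-n}\|v\|_2^2$$
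for every $y_0$. Hence $\kappa^2<bm\ell^{-n}$, and so $\ell^n<m^2K^{12}M^{10}$. This contradicts the hypothesis if $C_0$ is large enough.

**Step 3: summation.** For each $s$, the rows and columns in $X_0$ contribute norm at most $2/M$. The blocks with $\beta_s(A_i,A_j)\le\kappa$ together contribute at most $k\kappa\le1/M$. Summing over $\Sigma$ gives at most $3$.

By Step 2, each entry $(x,y)$ lies in a remaining block for at most $\ell$ values of $s$. The remaining matrix therefore has entries bounded by $\ell/Q$, and its norm is at most $\ell|X|/Q$. ∎

## 3. Proof of Theorem 1

Let $P$ be the projection onto the frequencies $S_N$. Divide $\mathbb T^n$ into *grid cubes* of side $1/L$, where $L=\lceil C_n\lambda\rceil$ and $C_n$ is large. We take $C=96C_0$ and $n\ge C$.

**Proposition 5.** Let $U$ be a nonempty union of grid cubes, and put $u=|U|$ and $Z=\min(1/u,L^nu)$. If $F$ is constant on grid cubes and supported in $U$, then
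$$\|PF\|_2^2\lessapprox u^{2/n}Z^{C/n^3}\|F\|_2^2.$$

*Deduction of Theorem 1.* Let $\|f\|_2=1$, and let $f^\flat$ be the average of $f$ on each grid cube. The Poincaré and Bernstein inequalities give $\|f-f^\flat\|_p\le\frac12\|f\|_p$, so it suffices to bound $f^\flat$.

Take $U=\{|f^\flat|>\alpha\}$ and $F=f^\flat1_U$. Then $\|F\|_2^2=\langle f,F\rangle\le\|PF\|_2$ and $\|F\|_2\ge\alpha u^{1/2}$. The proposition gives
$$\alpha u^{1/p}\lessapprox u^{1/n-\sigma}Z^{C/(2n^3)}.$$
The right side is bounded as follows.

- If $\sigma\le1/n-Cn^{-3}$, it is at most $1$, because $Z\le1/u$.
- If $\sigma\ge1/n+Cn^{-3}$, it is at most $L^{n\sigma-1}$, because $1\le Z\le L^nu$.
- If $\sigma=1/n$, it is at most $L^{C/(4n^2)}$, because $Z\le L^{n/2}$.

Summing over the $O(\log\lambda)$ dyadic heights $\alpha\ge1$ proves the theorem. ∎

### 3.1. Congruence projections

Let $P_d$ be the projection onto frequencies with $|k|^2\equiv N\pmod d$. Its multiplier is $d$-periodic, so it is convolution with a measure on
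$$G_d=d^{-1}\mathbb Z^n/\mathbb Z^n.$$
In particular, $P_d$ commutes with multiplication by $G_d$-invariant functions. Also $PP_d=P$.

A *step function* is a function constant on the cubes of some grid of mesh $1/L_1$, where $L_1\le\lambda^{O(1)}$ is an integer. Write $\mathbb E_d$ for the average over primes $d\in[D,2D]$, where $2\le D\le\lambda^{O(1)}$.

**Lemma 6.** For step functions $g$ and $g_d=P_dg_d$,
$$\mathbb E_d\|P_dg\|_2^2\lessapprox\|Pg\|_2^2+D^{-1}\|g\|_2^2,\tag{6}$$
$$\|(I-P)\mathbb E_dg_d\|_2^2\lessapprox D^{-1}\mathbb E_d\|g_d\|_2^2.\tag{7}$$

*Proof.* A step function satisfies $\|g(\cdot+h)-g\|_2^2\lesssim L_1|h|\|g\|_2^2$. Hence $\sum_{|k|>T}|\hat g(k)|^2\lesssim L_1T^{-1}\|g\|_2^2$, and so
$$\sum_k\log(N+|k|^2)|\hat g(k)|^2\lessapprox\|g\|_2^2.$$
For $k\notin S_N$, only $O(\log(N+|k|^2))$ primes divide $|k|^2-N$. There are $\gtrsim D/\log D$ primes in $[D,2D]$. Plancherel now gives (6). Cauchy–Schwarz at each frequency gives (7). ∎

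### 3.2. Proof of Proposition 5

Normalize $\|F\|_2=1$. By Hölder's inequality and the two cases of (3) proved in [BD], every normalized eigenfunction $f$ satisfies
$$\|f\|_{L^2(V)}\lessapprox\min\big(|V|^{\frac1{n+1}},(\lambda|V|)^{\frac1{n-1}}\big).\tag{8}$$
In particular, if $|V|\le Hu$ with $H\ge1$, then
$$\|f\|_{L^2(V)}\lessapprox H^{\frac1{n-1}}u^{\frac1n}Z^{\frac1{n(n-1)}}.\tag{9}$$

**Parameters.** Fix a small $\eta>0$. It suffices to prove the proposition with an extra factor $\lambda^{2\eta}$. We may therefore assume
$$u<\lambda^{-n\eta},\qquad\|PF\|_2\ge u^{1/n}.$$
Define $M,D,m,R$ by
$$M=\lambda^\eta Z^{8/n},\qquad D=M^{3C_0/n},\qquad m=D^{n/4},\qquad(4DR)^{n/2}=\frac1{2D^2u}.$$
Then $M\le u^{-9/n}$, so $D\le u^{-1/(2n)}$ and $R\gtrsim D^2$. Since $D$ exceeds a fixed power of $\lambda$, any fixed negative power of $D$ absorbs the losses in $\lessapprox$.

We will prove
$$\|PF\|_2^2\lessapprox\frac1{DR}.\tag{10}$$
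This suffices, because $1/(DR)\approx u^{2/n}D^{4/n}\le\lambda^\eta u^{2/n}Z^{C/n^3}$.

By the dual form of (8), and since $u^{1/(n+1)}\le1/D$,
$$\|Pg\|_2\lessapprox D^{-1}\|g\|_2\quad\text{if $g$ is supported in }U.\tag{11}$$
Let $U^+$ be the union of the cubes of $U$ and their neighbours. Put
$$\nu_d(y)=\#\big(U^+\cap(y+G_d)\big),\qquad\text{so that}\qquad\int\nu_d\le3^nd^nu.$$

**Step 1: the small prime.** Let $f=PF/\|PF\|_2$. For primes $\ell\in[D,2D]$, let $V_\ell=\{\nu_\ell>m\}$. This set is $G_\ell$-invariant. The union $W=\bigcup_\ell V_\ell$ has measure $\lesssim D^{1+3n/4}u$. Since $Z^{1/(n(n-1))}\le D^{1/16}$, (9) gives
$$\|f\|_{L^2(W)}\lessapprox D^{7/8}D^{1/16}u^{1/n}.$$

Choose unimodular $c_\ell$ with $c_\ell\langle F1_{V_\ell},f\rangle\ge0$, and set
$$g=\mathbb E_\ell\,c_\ell P_\ell(F1_{V_\ell})=\mathbb E_\ell\,c_\ell1_{V_\ell}P_\ell F.$$
By (6) and (11), $\mathbb E_\ell\|P_\ell F\|_2^2\lessapprox1/D$. Hence (7) gives $\|(I-P)g\|_2\lessapprox1/D$. Applying (11) to each $F1_{V_\ell}$ gives $\|Pg\|_2\lessapprox1/D$. Since $g$ is supported in $W$,
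$$\mathbb E_\ell|\langle F1_{V_\ell},f\rangle|=\langle g,f\rangle\lessapprox D^{-1/16}u^{1/n}.$$

By Markov's inequality, we can fix $\ell$ such that $|\langle F1_{V_\ell},f\rangle|\le\frac12\|PF\|_2$ and $\|P_\ell F\|_2^2\lessapprox1/D$. The step function $F_1=F1_{V_\ell^c}$ then satisfies
$$\Phi:=\|PF_1\|_2^2\ge\tfrac14\|PF\|_2^2,\qquad\|P_\ell F_1\|_2^2\lessapprox1/D.\tag{12}$$
We may assume $\Phi\ge1/(DR)$, since otherwise (10) holds.

**Step 2: the large prime.** Apply (6), with primes in $[R,2R]$, to $F_1$ and to $P_\ell F_1$. We obtain a prime $r\in[R,2R]$ such that, with $q=r\ell$,
$$\|P_rF_1\|_2^2\lessapprox\Phi+1/R,\qquad\|P_qF_1\|_2^2\lessapprox\Phi.\tag{13}$$
The set $V=\{\nu_q>Dq^nu\}$ is $G_q$-invariant and has measure $\lesssim1/D$. For $f_1=PF_1/\|PF_1\|_2$, (8) gives
$$|\langle F_11_V,f_1\rangle|=|\langle P_qF_1,1_Vf_1\rangle|\lessapprox\Phi^{1/2}D^{-1/(n+1)}.$$
Thus $F_2=F_11_{V^c}$ satisfies $\|PF_2\|_2^2\ge\Phi/4$.

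**Step 3: smoothing.** Let $\phi$ be a tensor product of smooth, even, nonnegative bumps of integral one supported in $[-\frac14,\frac14]$. Put $F_3=F_2*L^n\phi(L\,\cdot)$. Since $C_n$ is large, $\|PF_3\|_2^2\gtrsim\Phi$. Also $\|P_dF_3\|_2\le\|P_dF_1\|_2$ for every $d\mid q$.

The function $F_3$ vanishes outside
$$U_3=\big(U\setminus(V_\ell\cup V)\big)+\big[-\tfrac1{4L},\tfrac1{4L}\big]^n.$$
Suppose $y\in U_3$ arises from $y_0\in U\setminus(V_\ell\cup V)$. Then $y+z\in U_3$ implies $y_0+z\in U^+$. Consequently, for every $y\in\mathbb T^n$,
$$\#\big(U_3\cap(y+G_\ell)\big)\le m,\qquad\#\big(U_3\cap(y+G_q)\big)\le Dq^nu\le q^{n/2}/\ell.\tag{14}$$

Let $\mathcal S_t$ be the Fourier multiplier $e(t|k|^2)$. Expanding the congruence in additive characters gives
$$P_q=\frac1\ell P_r+\frac1rP_\ell-\frac1qI+\frac1q\sum_{a\in(\mathbb Z/q)^\times}e(-aN/q)\mathcal S_{a/q}.$$
Since $P\le P_q$, (12) and (13) yield
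$$\Phi\lessapprox\frac\Phi D+\frac{1+|\Theta|}q,\qquad\Theta=\sum_{a\in(\mathbb Z/q)^\times}e(-aN/q)\langle\mathcal S_{a/q}F_3,F_3\rangle.$$
The term $\Phi/D$ can be absorbed. To prove (10), it remains to show $|\Theta|\lesssim1$.

**Step 4: only $M$ times matter.** Note that $q\le u^{-2/n}\le L^2$. If $Z=1/u$, then $\Theta$ has at most $q\le M$ terms.

Suppose instead that $Z=L^nu$. For each $t$, choose a reduced fraction $a'/b$ with $b\le L$ and $|t-a'/b|\le1/(bL)$. Put $h(t)=b(1+L^2|t-a'/b|)$. For a fixed Schwartz function $w$, the standard Weyl bound is
$$\sup_y\Big|\sum_{k\in\mathbb Z}w(k/L)e(tk^2+ky)\Big|\lesssim Lh(t)^{-1/2}.$$
It follows from Poisson summation modulo $b$ and the bound for Gauss sums; compare [B2, Lemma 3.18]. Since $\|F_2\|_1^2\le u$, we obtain
$$|\langle\mathcal S_tF_3,F_3\rangle|\lesssim Zh(t)^{-n/2}.$$

The number of residues $a$ with $h(a/q)\le T$ is
$$\lesssim\sum_{b\le T}b\Big(1+\frac{qT}{bL^2}\Big)\lesssim T^2.$$
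Summing dyadically, the terms with $h(a/q)>Z^{4/n}$ contribute $\lesssim Z\cdot Z^{(4/n)(2-n/2)}\le1$. There remain $O(Z^{8/n})\le M$ terms.

**Step 5: repulsion.** By the evaluation of Gauss sums, $\mathcal S_{a/q}$ acts on each coset $y+G_q$ as a unimodular multiple of $T_s$, where $s=-(4a)^{-1}\bmod q$.

Take $X=\{x\in G:y+x/q\in U_3\}$. Points of $G$ congruent modulo $r$ correspond to points in one coset of $G_\ell$. By (14), $X$ has at most $m$ points in each such class, and $|X|\le Q/\ell$. Also
$$\ell^n\ge D^n=m^2M^{3C_0/2}.$$
Lemma 4 therefore bounds the operator formed from the remaining terms by $4$ on every coset. Integrating over cosets gives $|\Theta|\lesssim1$. ∎

## 4. Proof of Theorem 2

Now $n=3$. We use the divisor bound in the following standard form: every plane contains $\lessapprox1$ points of $S_N$ [BR, §2]. In particular,
$$\#\{(k,k')\in S_N^2:k-k'=t\}\lessapprox1\qquad(t\ne0).\tag{15}$$

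The next lemma is a version of the energy argument of Mockenhaupt and Tao [MT].

**Lemma 7.** Let $q$ be an odd prime and $B\subset\{a\in\mathbb F_q^3:|a|^2=N\}$. Suppose that for each $a\in B$ at most $\Delta$ points $b\in B$ satisfy $|a-b|^2=0$. Then
$$\mathbb E_{y\in\mathbb F_q^3}\Big|\sum_{a\in B}c_ae(a\cdot y/q)\Big|^4\lesssim(\log q)^2\big(|B|^{1/2}+\Delta\big)\Big(\sum_a|c_a|^2\Big)^2.$$

*Proof.* Let $B'\subset B$. If $a,b,c$ and $b+c-a$ lie in $B'$, then $(b-a)\cdot(c-a)=0$. At most $2\Delta|B'|^2$ triples have $|b-a|^2=0$ or $|c-a|^2=0$.

For fixed $a$, the vectors $b-a$ with $|b-a|^2\ne0$ have distinct directions, because a non-isotropic line meets the sphere at most twice. Two distinct directions have exactly one common orthogonal direction. By Cauchy–Schwarz, there are $O(|B'|^{3/2})$ orthogonal pairs among these vectors. Thus
$$E(B')\lesssim(|B|^{1/2}+\Delta)|B'|^2.$$
Now split the coefficients into $O(\log q)$ dyadic size classes and use the triangle inequality in $L^4$. Coefficients below $q^{-3}\max|c_a|$ are estimated trivially. ∎

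Fix $\eta>0$. Put $D=\lambda^\eta$, and fix an integer $J>1/\eta$, so that $D^J>2\lambda$. Given primes $q_1,\dots,q_J$, the *$j$-cells* of a set are its nonempty intersections with residue classes modulo $q_1\cdots q_j$.

**Lemma 8.** Let $A\subset S_N$ be nonempty. There are a subset $A'$ with $|A'|\gtrapprox|A|$, distinct primes $q_1,\dots,q_J\in[D,2D]$, and numbers $n_0=|A|,n_1,\dots,n_J=1$ such that, with $b_j=2n_{j-1}/n_j$:

1. every $j$-cell of $A'$ has at most $n_j$ points;
2. every $(j-1)$-cell contains at most $b_j$ of the $j$-cells, and $1\le b_j\lessapprox D^2$;
3. the reduction of every $(j-1)$-cell modulo $q_j$ satisfies the hypothesis of Lemma 7 with $\Delta\lessapprox b_j^{1/2}$.

*Proof.* Start with $A_0=A$. Suppose that the $(j-1)$-cells of $A_{j-1}$ have sizes in $(n_{j-1}/2,n_{j-1}]$. For $k\in A_{j-1}$, let $\iota_q(k)$ count the points $k'\ne k$ in its cell with $q\mid|k-k'|^2$.

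We have $0<|k-k'|^2\le4N$. So for some unused prime $q_j\in[D,2D]$, the mean of $\iota_{q_j}$ is $\lessapprox n_{j-1}/D$. After discarding at most half the points, this bound holds pointwise.

Split the remaining points into $j$-cells. Choose a power of two $n_j$ such that the cells with sizes in $(n_j/2,n_j]$ contain a fraction $\gtrsim1/\log\lambda$ of the points. Let $A_j$ be their union.

There are at most $2|A_{j-1}|/n_{j-1}$ parent cells, and each splits into at most $2q_j^2$ classes. Hence $n_j\gtrapprox n_{j-1}/D^2$, which gives $b_j\lessapprox D^2$. The other assertions in item 2 follow from the cell sizes.

Each other residue at distance zero from that of $k$ contributes more than $n_j/2$ to $\iota_{q_j}(k)$. So $\Delta\lessapprox1+b_j/D\lessapprox b_j^{1/2}$.

Items 1–3 pass to subsets, so we may take $A'=A_J$. Its $J$-cells are singletons because $D^J>2\lambda$. ∎

*Proof of Theorem 2.* Let $m=|A|$, and let $f=\sum_{k\in A'}c_ke(k\cdot x)$ with $|c_k|\le1$. Write $f_\tau$ for the part of $f$ with frequencies in $\tau$. Define
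$$g_j=\sum_{j\text{-cells }\tau}|f_\tau|^2,\qquad M_j=b_1\cdots b_j=2^jm/n_j.$$
We have $\int g_j\le m$ and $|f|^2\le M_jg_j$. There are at most $mn_j$ pairs of points in a common $j$-cell. By (15) and Plancherel,
$$\Big\|g_j-\int g_j\Big\|_2^2\lessapprox mn_j\lesssim m^2/M_j.\tag{16}$$

For an $(i-1)$-cell $\tau$ with children $\tau'$, apply Lemma 7 to $y\mapsto f_\tau(x+y/q_i)$. Its coefficients are the numbers $f_{\tau'}(x)$. Minkowski's inequality over $\tau$ then gives
$$\mathbb E_{y\in\mathbb F_{q_i}^3}\,g_{i-1}(x+y/q_i)^2\lessapprox b_i^{1/2}g_i(x)^2.$$
The set $V_j=\{g_j>2m\}$ is invariant under $G_{q_i}$ for all $i\le j$. Integrate the last inequality over $V_j$ for $i=1,\dots,j$. Since $g_j\le2(g_j-\int g_j)$ on $V_j$, (16) gives
$$\int_{V_j}|f|^4\lessapprox M_j^{1/2}\int_{V_j}g_j^2\lessapprox m^2M_j^{-1/2}.$$

Given $\sqrt{2m}\le\alpha\le m$, take the largest $j$ with $2mM_j\le\alpha^2$. Then $j<J$, so $M_j\gtrapprox\alpha^2/(mD^2)$. Also $\{|f|>\alpha\}\subset V_j$. Hence
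$$|\{|f|>\alpha\}|\lessapprox Dm^{5/2}\alpha^{-5}.$$
Since $|f|\le m$, this gives $\|f\|_5\lessapprox D^{1/5}|A|^{1/2}$.

Repeated use of Lemma 8 partitions $A$ into $\lessapprox1$ such sets $A'$. The same bound therefore holds for arbitrary coefficients of modulus at most one on $A$. A dyadic decomposition of the coefficients gives $\|f\|_5\lessapprox\lambda^{\eta/5}\|f\|_2$ for every eigenfunction. Since $\eta$ is arbitrary, the theorem follows. ∎

## 5. Proof of Theorem 3

Let $\Lambda$ be the frequency lattice of the torus. Put $R=\lambda/\delta$ and $B_p=\lambda^{n\sigma-1/2}\delta^{1/2}$.

**Proposition 9.** For $\lambda^{-1}\le\delta\le1$ and $\frac1{n+1}\le\sigma\le\frac1n$,
$$\|P_{\lambda,\delta}\|_{2\to p}\lessapprox(\lambda\delta)^{(n-1)\sigma/2}+B_p+R^{((n+1)\sigma-1)/2}.$$

The third term is at most $B_p$ exactly when $\delta\ge\lambda^{-(n-1)/(n+1)}$. This proves Theorem 3(a) for these $\sigma$. At $\sigma=\frac1{n+1}$ the first term dominates, and interpolation with $L^2$ covers smaller $\sigma$. At $\sigma=\frac1n$ the second term dominates, and Bernstein's inequality covers larger $\sigma$.

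### 5.1. Proof of Proposition 9

Define $\theta\in[0,1]$ by $\theta\sigma=(n+1)\sigma-1$. After a finite decomposition and a rotation, the frequencies of $f$ have the form
$$\lambda\big(y,\varphi(y)+O(1/R)\big),\qquad|y|\le\tfrac12,\qquad\varphi(y)=-\sqrt{1-|y|^2}.$$
Let $K$ be a large integer depending on $\varepsilon$, and let $J$ be maximal with $K^{2J}\le R$. We use the $K$-adic cubes $\tau\subset\mathbb R^{n-1}$ that meet $\{|y|\le\frac12\}$. A cube of *level $j$* has side $K^{-j}$, and we take $2\le j\le J$. Its centre is $c_\tau$, and $f_\tau$ is the part of $f$ with $y\in\tau$. Constants below are independent of $K$ unless indicated.

**Decoupling near a hyperplane.** We use the theorem of [BD] in the following form. Consider the $O(H^{-2})$-neighbourhood of a bounded piece of the paraboloid in $\mathbb R^d$. Its $\ell^2$ decoupling constant in $L^p$, for caps of diameter $O(1/H)$ with $\gtrsim1/H$-separated centres, is
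$$\lesssim_\varepsilon H^\varepsilon\big(1+H^{(d+1)\sigma-1}\big).$$
This applies to trigonometric polynomials, with norms taken as mean values.

Let $\tau$ have level $j<J$. Let $\mathcal C$ be a set of its children whose centres lie within $O(sK^{-j-1})$ of a hyperplane, where $1\lesssim s\lesssim K$. We claim that
$$\Big\|\sum_{\tau'\in\mathcal C}f_{\tau'}\Big\|_p\lesssim_\varepsilon K^\varepsilon s^{\theta\sigma}\Big(\sum_{\tau'\in\mathcal C}\|f_{\tau'}\|_p^2\Big)^{1/2}.\tag{17}$$

To see this, rescale $\tau$ parabolically. Since $2\le j<J$, the Taylor error and the shell thickness both become $O(K^{-2})$. After an affine change of variables, the frequencies lie within $O(K^{-2})$ of the paraboloid $\{(y,|y|^2)\}$, with $|y_1|\lesssim s/K$. They therefore lie within $O(s^2/K^2)$ of a cylinder over the paraboloid in $\mathbb R^{n-1}$.

Since $\sigma\le1/n$, decoupling in dimension $n-1$, with Fubini and Minkowski, splits $\mathcal C$ into groups of diameter $O(s/K)$ at cost $O_\varepsilon(K^\varepsilon)$. Rescaling each group and decoupling in dimension $n$ costs $O_\varepsilon(s^{\theta\sigma+\varepsilon})$. This proves (17).

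**The height function.** Put $w=\lambda K^{-J}$. Then $1\le w\le K^{2J}$ and $w\approx_K(\lambda\delta)^{1/2}$. Set
$$\mathcal B=\max\big(w^{n-1},\ w^nK^{-J(1-\theta)},\ K^{J\theta}\big).$$
Up to constants depending on $K$, $\mathcal B^\sigma$ is the bound in the proposition.

Define $\gamma_r$ by $K^{J\gamma_r}=\mathcal Bw^{-r}$ for $0\le r\le n$. Then $\gamma_r$ is affine in $r$, lies in $[-1,2n]$, and satisfies
$$\gamma_0\ge\theta,\qquad\gamma_r\ge0\quad(r<n),\qquad\gamma_n\ge\theta-1.\tag{18}$$

For $\tau$ of level $j$, let
$$A_\tau(t',t_n)=w^{-1}\big(t',\,K^j(t_n-\nabla\varphi(c_\tau)\cdot t')\big).$$
For a primitive sublattice $\Gamma\subset\Lambda$ of rank $r$, let $d_\tau(\Gamma)$ be the covolume of $A_\tau\Gamma$ in its span, with $d_\tau(\{0\})=1$. Define
$$v_\tau(\Gamma)=\frac{K^{10nr^2+(J-j)\gamma_r}}{d_\tau(\Gamma)},\qquad h(\tau)=\max_\Gamma v_\tau(\Gamma).$$

Covolumes satisfy $d(\Gamma\cap\Gamma')\,d(\Gamma\vee\Gamma')\le d(\Gamma)\,d(\Gamma')$, where $\vee$ denotes the primitive closure of the sum [EMM, §5]. If $\Gamma\ne\Gamma'$ both have rank $r$, their intersection and join have ranks $r-i$ and $r+i$ with $i\ge1$. So $v_\tau(\Gamma)v_\tau(\Gamma')\le K^{-20n}h(\tau)^2$. Therefore
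$$\text{in each rank, at most one }\Gamma\text{ has }v_\tau(\Gamma)>K^{-10n}h(\tau).\tag{19}$$

**The induction.** We prove by downward induction on $j$ that
$$\|f_\tau\|_p\lesssim(C_\varepsilon K^{2\varepsilon})^{J-j}h(\tau)^\sigma\|f_\tau\|_2.\tag{20}$$

At level $J$, every difference $t$ of two frequencies of $f_\tau$ satisfies $|A_\tau t|\lesssim1$. By Minkowski's second theorem, the number of frequencies is $\lesssim\max_\Gamma d_\tau(\Gamma)^{-1}\le h(\tau)$. Interpolating between $L^2$ and $L^\infty$ gives (20).

Now let $\tau'$ be a child of $\tau$. Then $A_{\tau'}=g_zA_\tau$, where
$$g_z(x',x_n)=\big(x',K(x_n-z\cdot x')\big),\qquad z=K^j\big(\nabla\varphi(c_{\tau'})-\nabla\varphi(c_\tau)\big)=O(1).$$
One singular value of $g_z$ is comparable to $K$, and the others are comparable to $1$. Thus, for every $\Gamma$, the ratio $s=d_{\tau'}(\Gamma)/d_\tau(\Gamma)$ satisfies $1\lesssim s\lesssim K$, and
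$$v_{\tau'}(\Gamma)/v_\tau(\Gamma)=K^{-\gamma_r}/s\in[K^{-2n-2},K^2].$$

If $\Gamma$ attains $h(\tau')$, it follows that $v_\tau(\Gamma)\ge K^{-2n-4}h(\tau)$. By (19), there are at most $n+1$ such sublattices as $\tau'$ varies. Sort the children by a maximizing $\Gamma$ and by the dyadic size of $s$. This gives $O(\log K)$ classes. In each class,
$$h(\tau')\lesssim K^{-\gamma_r}s^{-1}h(\tau).$$

We check that this decrease pays for decoupling the class, apart from the factor $K^\varepsilon$.

- **Rank $0$.** Here $s=1$. Decoupling an arbitrary set of children costs $K^{\theta\sigma}$, and $\gamma_0\ge\theta$.
- **Rank $n$.** Here $s=K$. The cost is again $K^{\theta\sigma}$, and $\gamma_n+1\ge\theta$.
- **Rank $1\le r<n$.** Fix a unit vector $x$ in the span of $A_\tau\Gamma$. All singular values of $g_z$ on this span are $\gtrsim1$, so $|g_zx|\lesssim s$. Thus $|x_n-z\cdot x'|\lesssim s/K$. If $|x'|$ is below a small constant, this forces $s\approx K$. Otherwise it confines $z$ to a slab of width $O(s/K)$. Moreover,
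$$z=\nabla^2\varphi(c_\tau)K^j(c_{\tau'}-c_\tau)+O(K^{-2}).$$
So (17) applies in either case. Its cost $s^{\theta\sigma}$ is covered, because $\theta\le1$ and $\gamma_r\ge0$.

Summing over the classes and using $L^2$ orthogonality proves (20).

At level $2$ we have $d_\tau(\Gamma)\gtrsim_\Lambda w^{-r}$, so $h(\tau)\lesssim_K\mathcal B$. Choose $K$ with $C_\varepsilon\le K^\varepsilon$, and sum over the $O_K(1)$ cubes of level $2$. Since $K^J\le\lambda$, we obtain $\|f\|_p\lesssim_\varepsilon\lambda^{3\varepsilon}\mathcal B^\sigma\|f\|_2$. ∎

### 5.2. Removing the loss at $p^*$

Let $\delta=\lambda^{-\rho}$ with $0<\rho<\frac{n-1}{n+1}$. We prove (2) by Bourgain's level-set argument [B2]. Fix $p<p^*$ so close to $p^*$ that Proposition 9 gives $\|P_{\lambda,\delta}\|_{2\to p}\lessapprox B_p$. This is possible because $\lambda\delta$ is a positive power of $\lambda$.

Let $\omega_\lambda$ be surface measure on the sphere of radius $\lambda$. Take an even Schwartz function $\chi\ge0$ with $\chi\ge1$ on $B(0,2)$ and with $\hat\chi$ compactly supported. The multiplier $\delta^{1-n}\omega_\lambda*\chi(\cdot/\delta)$ is nonnegative, and is $\gtrsim1$ on the shell. By Poisson summation, its kernel is a constant times the periodization of $\delta\,\hat\omega_\lambda(x)\hat\chi(\delta x)$.

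Split this function with a fixed smooth cutoff equal to one on $|x|\le1$.

- The near part has multiplier $O_A\big(\delta(1+||\xi|-\lambda|)^{-A}\big)$ for every $A$. Sogge's bound [S] states that $\|P_{\lambda,1}\|_{2\to p}\lesssim\lambda^{n\sigma-1/2}$ for $\sigma\ge\frac1{n+1}$. So the near part has $L^{p'}\to L^p$ norm $O(B_p^2)$ and $L^1\to L^\infty$ norm $O(B_\infty^2)$.
- Since $|\hat\omega_\lambda(x)|\lesssim(\lambda/|x|)^{(n-1)/2}$, the periodized far part is $O(Y)$, where $Y=(\lambda/\delta)^{(n-1)/2}$.

Our restriction on $\rho$ gives $Y\le\lambda^{-c}B_\infty^2$ for some $c>0$.

Let $f=P_{\lambda,\delta}f$ with $\|f\|_2=1$. The kernel bounds give $\|f\|_\infty\lesssim B_\infty$. Put $E_\alpha=\{|f|>\alpha\}$. Testing $f$ against $1_{E_\alpha}f/|f|$ gives
$$\alpha^2|E_\alpha|^2\lesssim B_p^2|E_\alpha|^{2/p'}+Y|E_\alpha|^2.$$
Thus $|E_\alpha|\lesssim(B_p/\alpha)^p$ once $\alpha$ exceeds a large multiple of $Y^{1/2}$. Below that height we use $\|f\|_p\lessapprox B_p$. For small enough $\varepsilon$,
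$$\int|f|^{p^*}\lesssim\lambda^\varepsilon Y^{(p^*-p)/2}B_p^p+B_\infty^{p^*-p}B_p^p\lesssim B_{p^*}^{p^*}.$$
Since $B_{p^*}=(\lambda\delta)^{1/2}$, this is (2). The equivalence proved in [BSSY] now gives Theorem 3(b). ∎
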